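\documentclass[11pt]{article}

\usepackage{fullpage}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{definition}{Definition}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{example}[definition]{Example}

\title{A Roberts Theorem for Non-Wasteful Combinatorial Auctions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
When every bidder wants a single item, such as one advertising slot, the seller can choose among many truthful auctions. Bidder-optimal stable matchings give a family that contains the Vickrey-Clarke-Groves (VCG) mechanism and much else. It is natural to look for a similar family for bidders who want several items.

Roberts' theorem suggests that little can be found beyond VCG, but it does not apply to auctions, where a bidder is indifferent to how the other items are divided. The known extensions to three or more bidders assume independence of irrelevant alternatives or a similar restriction on how one bid may affect the other bidders.

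In this paper, we prove a characterization with no such restriction. Consider any number of bidders with arbitrary monotone valuations over at least two items. We show that a deterministic truthful mechanism that is non-wasteful, has continuous prices, and guarantees any finite approximation of the welfare is a weighted VCG mechanism, up to ties. Consequently every such mechanism solves an NP-hard problem exactly, however poor its approximation guarantee, and no such mechanism exists if bidders may also have maximum prices. The proof reads off the prices of ordinary bidders from a contest between two very large ones, and proceeds by induction on the number of bidders interested in a set of items.
\end{abstract}

\section{Introduction}

Which truthful auctions can a seller run? For a single item the answer is well known: any monotone allocation rule will do. For bidders who want one of several items there is still a large supply. Aggarwal, Muthukrishnan, P\'al and P\'al \cite{AMPP} showed that the Generalized Second Price auction and VCG both compute bidder-optimal stable matchings, and built from this a truthful mechanism that handles minimum and maximum prices. They asked whether their incentive result survives when a bidder may take several items.

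Behind this question lies a basic open problem of mechanism design, which is to describe the truthful combinatorial auctions. For unrestricted preferences, Roberts \cite{Roberts} proved that every truthful mechanism maximizes a weighted sum of values, up to additive constants. Lavi, Mu'alem and Nisan \cite{LMN} carried this over to auctions under an extra hypothesis, \emph{independence of irrelevant alternatives} (IIA). With two bidders who share all the items, IIA comes for free. With three it does not. One bidder may change the contest between two others without changing her own bundle, and her incentive constraints say nothing about such a change. Even a bidder who is outbid on everything might select the rules for the rest.

We show that this cannot happen in a mechanism that does not waste items, whose prices vary continuously with the bids, and whose welfare grows without bound as the optimal welfare does. Every such truthful mechanism is weighted VCG. We assume neither IIA, nor non-bossiness, nor anonymity, nor invariance under a change of currency. To our knowledge this is the first Roberts-type theorem for combinatorial auctions with three or more bidders that assumes no such independence or symmetry.

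The result separates unit demand from general demand. Stable matchings with exchange rates satisfy all our hypotheses on unit-demand valuations, and they are not weighted VCG. Once bidders may value bundles freely, the seller can choose one number per bidder and nothing else.

The idea of the proof is to let a bidder $i$ bid very high on a set $T$, and to raise a second bidder's bid on the set of all items until the two are tied. Nobody else can then win, so this \emph{duel} is a two-player problem. It reveals how the second bidder's price for \emph{every} bundle depends on $i$'s bid. Those prices do not depend on the second bidder's own report, so what we learn remains true when she bids normally. Doing this for each bidder in turn shows that all winners of items outside $T$ are displaced by $i$ at one common threshold. This gives an identity between their utilities, and the identity forces VCG prices.

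\section{Related Work}

\paragraph{Matching Markets.}
Demange and Gale \cite{DG} proved that the bidder-optimal stable outcome is truthful for unit-demand bidders, with general continuous utilities on both sides of the market. The mechanism of \cite{AMPP} adds minimum and maximum prices, and D\"utting, Henzinger and Weber \cite{DHW} treat piecewise linear utilities with different slopes. For unit-demand bidders with general preferences over money, the minimum price Walrasian mechanism has been characterized through efficiency \cite{MS} and through equal treatment of equals \cite{KMS}. When bidders want several items and have budgets or income effects, truthfulness is known to conflict with Pareto efficiency \cite{DLN,KS}.

\paragraph{Characterizations of Truthful Mechanisms.}
If the allocation is assumed to be efficient, the payments must be those of VCG up to constants \cite{GL,Holmstrom}. Our concern is the allocation itself. The closest earlier work is \cite{LMN}, which shows that decisive, non-degenerate truthful combinatorial auctions satisfying IIA are ``almost affine maximizers''. Two-bidder characterizations for smaller classes of valuations appear in \cite{DS,CKV}. Kov\'acs and Vidali \cite{KV} handle any number of additive bidders and two items. They assume decisiveness, continuous payments, and strong monotonicity, which plays the role of IIA. Our hypotheses are not comparable with those of \cite{LMN}. We drop IIA and add non-wastefulness and continuity, and non-wastefulness also removes the additive constants from the conclusion.

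Dobzinski and Nisan \cite{DN} found non-affine multi-unit auctions for two bidders, which sometimes leave items unsold. We follow them in studying price functions rather than the allocation, and in using a welfare guarantee to force someone to win. Freezing all bidders but two is also a central device in the proof of the Nisan--Ronen conjecture \cite{CKK}. Nisan and Ronen \cite{NR} showed that truthful \emph{VCG-based} auctions satisfying a mild non-wastefulness condition must solve an intractable problem. Corollary~\ref{cor:hard} reaches such a conclusion without assuming a VCG form.

\medskip
Section~\ref{sec:model} gives the model and the results. Section~\ref{sec:duel} describes the duel, and Section~\ref{sec:analysis} derives the main theorem. Section~\ref{sec:consequences} contains consequences and examples. The lemmas are proved in Appendices \ref{app:duel}--\ref{app:fees}.

\section{Auction Model with General Valuations}
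\label{sec:model}

There is a set $I$ of $n\ge2$ bidders and a set $J$ of $m\ge 2$ items. A \emph{valuation} is a monotone function $v:2^J\to\mathbb R_{\ge0}$ with $v(\emptyset)=0$, and every bidder may have any valuation. For nonempty $X$, the \emph{single-minded} valuation $[X:t]$ equals $t$ on supersets of $X$ and $0$ elsewhere. We write $u\vee v$ for the pointwise maximum and $x^+$ for $\max(x,0)$.

A \emph{mechanism} maps each profile $v=(v_1,\dots,v_n)$ deterministically to disjoint bundles $X_1,\dots,X_n$ and to payments. It is \emph{truthful} if reporting her valuation always maximizes a bidder's value minus payment. The \emph{welfare} is $\sum_i v_i(X_i)$.

\paragraph{Prices.}
Fix a truthful mechanism, a bidder $i$ and the other reports $v_{-i}$. Her payment then depends only on the bundle she gets.

\begin{definition}[Price]
The \emph{price} $P_i(X;v_{-i})$ is the least payment at which $i$ can get a superset of $X$, minus the least payment she can make at all. She \emph{demands} the bundles $X$ that maximize $v_i(X)-P_i(X;v_{-i})$. The maximum is her \emph{utility}.
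\end{definition}

Prices are monotone in $X$, and $P_i(\emptyset;v_{-i})=0$. By truthfulness, each bidder gets a bundle that she demands.

\begin{definition}[Requirements]
A truthful mechanism is
\begin{itemize}
\itemsep0pt
\item \emph{non-wasteful} if at no profile is there a bidder $i$ and a set $Y$ with $v_i(X_i\cup Y)>v_i(X_i)$ and $v_k(X_k\setminus Y)=v_k(X_k)$ for all $k\ne i$;
\item \emph{responsive} if for every $C$ there is $K(C)\ge C$ such that the welfare exceeds $C$ whenever the optimal welfare exceeds $K(C)$;
\item \emph{continuous} if each price $P_i(X;v_{-i})$ is a continuous function of $v_{-i}$.
\end{itemize}
\end{definition}

Non-wastefulness only forbids withholding from a bidder items that nobody else would miss. It does not compare the values of different bidders. Any finite approximation ratio implies responsiveness. Responsiveness makes all prices finite, because a high enough bid $[J:c]$ wins $J$.

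It is convenient to shrink each bidder's bundle to an inclusion-minimal subset of the same value. We say that she \emph{receives} this subset. The following facts are immediate for a truthful non-wasteful mechanism, and we use them throughout.
\begin{itemize}
\item[(A1)] Each bidder demands the bundle she receives. This bundle has positive value if it is nonempty, and it is nonempty if her utility is positive.
\item[(A2)] No bidder's value rises if all the items that nobody receives are added to her bundle.
\end{itemize}

\paragraph{Weighted VCG.}
Given weights $\gamma_1,\dots,\gamma_n>0$, let $W(X;v)$ be the maximum of $\sum_k\gamma_kv_k(X_k)$ over allocations of the items in $X$ to the bidders listed in $v$. Put
$$
Q_i(X;v_{-i})=W(J;v_{-i})-W(J\setminus X;v_{-i}).
$$
A \emph{weighted VCG} mechanism selects an allocation of maximum weighted welfare and charges $Q_i(X_i;v_{-i})/\gamma_i$. Recall that
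\begin{equation}
\label{eq:vcg}
\max_X\big(\gamma_iv_i(X)-Q_i(X;v_{-i})\big)=W(J;v)-W(J;v_{-i}),
\end{equation}
and that $X$ attains this maximum exactly when some allocation of maximum weighted welfare gives $X$ to $i$. Every weighted VCG mechanism is truthful, non-wasteful, responsive and continuous.

\subsection{Our Results}

Our main result is the converse.

\begin{theorem}[Characterization]
\label{thm:main}
For every truthful, non-wasteful, responsive and continuous mechanism there are weights $\gamma_1,\dots,\gamma_n>0$ such that
$$
P_i(X;v_{-i})=Q_i(X;v_{-i})/\gamma_i\qquad\text{for all $i$, $X$ and $v_{-i}$.}
$$
In particular, each bidder gets a bundle that she gets in some allocation of maximum weighted welfare. Whenever that allocation is unique, the mechanism selects it.
\end{theorem}

If all bidders are known to be single-minded, a greedy non-wasteful mechanism is truthful and achieves a $\sqrt m$-approximation in polynomial time \cite{LOS}. A mechanism that must accept general valuations cannot be fast even on these inputs.

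\begin{corollary}[Hardness]
\label{cor:hard}
Suppose that for all $n,m$ there is a truthful, non-wasteful, continuous mechanism with approximation ratio at most $2^{\mathrm{poly}(n,m)}$, and that one polynomial-time algorithm computes the allocations of these mechanisms on rational single-minded bids. Then $\mathrm P=\mathrm{NP}$.
\end{corollary}

As in \cite{AMPP}, a bidder with a \emph{maximum price} prefers getting nothing to paying more than that price, and otherwise maximizes value minus payment.

\begin{corollary}[Maximum prices]
\label{cor:budget}
Let bidders report a valuation and, if they have one, a maximum price. Require that payments be non-negative and that the zero valuation pay nothing. Then no truthful non-wasteful mechanism is responsive and continuous on the profiles without maximum prices.
\end{corollary}

\section{A Duel Between Two Large Bidders}
\label{sec:duel}

From now on the mechanism satisfies the hypotheses of Theorem~\ref{thm:main}. Fix a partition of $J$ into nonempty sets $T$ and $S$. For a bidder $i$, we want to determine
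$$
\Delta_i(v_{-i})=P_i(J;v_{-i})-P_i(T;v_{-i})\ \ge 0,
$$
the price of adding $S$ to $T$. We let her report
$$
L(a,z)=[T:a]\vee[J:a+z],\qquad z\ge0 .
$$
Call a number $a$ \emph{large} for $v_{-i}$ if $a>K(C)$ for some $C>1+\sum_{k\ne i}v_k(J)$. This condition is open in both $a$ and $v_{-i}$. If $a$ is large, responsiveness forces $i$ to receive $T$ or $J$. She receives $T$ if $z=0$ or $z<\Delta_i$, and $J$ if $z>\Delta_i$.

Now pick a second bidder $h\neq i$, with valuation $u$, and let $w$ be the profile of the remaining bidders. Define
$$
\alpha(a)=P_h(J;[T:a],w),\qquad \beta(c)=P_h(J;[J:c],w),\qquad u^b=u\vee[J:b].
$$
Let $U(a,z)$ be the utility of $h$ with valuation $u$ against $(L(a,z),w)$, and let $U(a)=U(a,0)$. In the duel, $h$ reports $u^b$ with $b$ so high that she competes with $i$.

\begin{lemma}[Duel]
\label{lem:duel}
Let $a$ and $c$ be large for $(u,w)$, and let $z\ge 0$.
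\begin{enumerate}
\itemsep0pt
\item[(i)] On large arguments, $\beta$ is continuous, strictly increasing and unbounded. Also $P_i(J;u^{\beta(c)},w)=c$.
\item[(ii)] If $b=\alpha(a)+U(a)$, then $b=\beta\big(a+\Delta_i(u^b,w)\big)$.
\item[(iii)] Let $e=(\beta(a+z)-\alpha(a))^+$. Then $U(a,z)=(U(a)-e)^+$. If $h$, with valuation $u$, demands a nonempty bundle against $L(a,z)$, then $e\le U(a)$, and she also demands that bundle against $[T:a]$.
\end{enumerate}
\end{lemma}

Part (iii) concerns the original valuation $u$, so it applies to all bidders other than $i$ at once. As $z$ grows, each of them sees a rising entry fee. She keeps her bundle until the fee uses up her utility, and then she leaves. Since nobody switches bundles, a winner who left early would leave items unsold. So all winners leave together.

\begin{lemma}[Common threshold]
\label{lem:threshold}
Let $a$ be large for $(u,w)$. If $h$, with valuation $u$, demands a bundle of positive value against $([T:a],w)$, then
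$$
\beta\big(a+\Delta_i(u,w)\big)=\alpha(a)+U(a).
$$
\end{lemma}

\section{Analysis}
\label{sec:analysis}

We first determine each bidder's prices for nonempty bundles up to a common additive term, using weights that may depend on the bidder. We then show that the weights agree and that the additive term vanishes.

\subsection{Marginal Prices}

Given positive numbers $\gamma_{ik}$, let $W_i(X;v)$ be the maximum of $\sum_k\gamma_{ik}v_k(X_k)$ over allocations of $X$ to the bidders listed in $v$.

\begin{proposition}
\label{prop:marginal}
There are numbers $\gamma_{ik}>0$ with $\gamma_{ik}\gamma_{ki}=1$ such that, for all $i$, all $v_{-i}$ and all nonempty $T$,
$$
P_i(J;v_{-i})-P_i(T;v_{-i})=W_i(J\setminus T;v_{-i}).
$$
\end{proposition}

The case $T=J$ is trivial, so fix $T$ and $S$ as before. Call a bidder \emph{interested} if her value for $S$ is positive. We prove the following statement by induction on $r$.
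\begin{itemize}
\item[$H(r)$:] For every $i$ and every $v_{-i}$ with at most $r$ interested bidders, $\Delta_i(v_{-i})=W_i(S;v_{-i})$.
\end{itemize}
Statement $H(0)$ says that $\Delta_i=0$ when nobody else is interested. If it failed, then with $a$ large and $0<z<\Delta_i$, the report $L(a,z)$ would receive $T$ while nobody receives any part of $S$. This contradicts (A2).

For the next three lemmas, let $r\ge1$ and assume $H(r-1)$. A profile $w$ of the bidders other than $i$ and $h$ is \emph{admissible} if it has at most $r-1$ interested bidders.

\begin{lemma}[Linearity]
\label{lem:linear}
Let $w$ be admissible, and write $W=W_i(S;w)$.
\begin{enumerate}
\itemsep0pt
\item[(a)] For sufficiently large arguments, $\alpha$ and $\beta$ are affine with the same slope $\lambda=\lambda_{ih}(w)>0$.
\item[(b)] For each $X\subseteq S$, the price $P_h(X;[T:a],w)$ equals a constant $f_h(X;w)$ for all sufficiently large $a$. Moreover $f_h(S;w)\le W/\gamma_{ih}$.
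\item[(c)] For a valuation $u$, let $\bar U=\max_{X\subseteq S}(u(X)-f_h(X;w))$. Then $\bar U=\lambda(\Delta_i(u^b,w)-W)$ for all sufficiently large $b$. If a bundle of positive value attains the maximum, then also $\bar U=\lambda(\Delta_i(u,w)-W)$.
\end{enumerate}
\end{lemma}

We have not yet specified the weights. For $r=1$ we have $W=0$, and the lemma holds whatever positive weights are used. We may therefore \emph{define}
$$
\gamma_{ih}=1/\lambda_{ih}(0),
$$
where $0$ is the profile of zero valuations. The function $\beta$ does not involve $T$, so neither do the weights. By Lemma~\ref{lem:duel}(i) with $u=0$, exchanging the roles of $i$ and $h$ replaces $\beta$ by its inverse. Hence
\begin{equation}
\label{eq:inverse}
\lambda_{ih}(w)\lambda_{hi}(w)=1
\end{equation}
for all admissible $w$, and in particular $\gamma_{ih}\gamma_{hi}=1$.

The next lemma rules out that other bidders select the weights.

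\begin{lemma}[Slopes]
\label{lem:slope}
For every admissible $w$, $\lambda_{ih}(w)=1/\gamma_{ih}$.
\end{lemma}

\begin{lemma}[Prices within $S$]
\label{lem:inner}
For every admissible $w$ and every $X\subseteq S$,
$$
\gamma_{ih}f_h(X;w)=W_i(S;w)-W_i(S\setminus X;w).
$$
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:marginal}]
It remains to deduce $H(r)$. Let $v_{-i}$ have between $1$ and $r$ interested bidders, and let $i$ report $[T:a]$ with $a$ sufficiently large. By (A2), some bidder $h$ receives a nonempty subset of $S$. She is interested, so the profile $w$ of the remaining bidders is admissible. Lemmas \ref{lem:linear}(c) and \ref{lem:slope} give $\Delta_i(v_{-i})=W_i(S;w)+\gamma_{ih}\bar U$. Lemma~\ref{lem:inner}, with (\ref{eq:vcg}) applied to the items $S$, gives $\gamma_{ih}\bar U=W_i(S;v_{-i})-W_i(S;w)$. Hence $\Delta_i(v_{-i})=W_i(S;v_{-i})$.
\end{proof}

\subsection{Weights and Entry Fees}

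\begin{lemma}[Consistency]
\label{lem:consistent}
There are $\gamma_1,\dots,\gamma_n>0$ such that $\gamma_{ik}=\gamma_k/\gamma_i$ for all $i\ne k$.
\end{lemma}

Define $W$ and $Q_i$ using these weights, and put $\varphi_i(v_{-i})=\gamma_iP_i(J;v_{-i})-W(J;v_{-i})$. Proposition~\ref{prop:marginal} now reads
\begin{equation}
\label{eq:fee}
\gamma_iP_i(X;v_{-i})=Q_i(X;v_{-i})+\varphi_i(v_{-i})\qquad\text{for all }X\ne\emptyset .
\end{equation}
So each bidder faces VCG prices together with an entry fee, which could be positive or negative.

\begin{lemma}[No entry fees]
\label{lem:fees}
$\varphi_i(v_{-i})=0$ for all $i$ and $v_{-i}$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The formula for the prices follows from (\ref{eq:fee}) and Lemma~\ref{lem:fees}. Each bidder gets a bundle she demands, and this bundle therefore attains the maximum in (\ref{eq:vcg}). The claims about the allocation follow.
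\end{proof}

\section{Consequences and Examples}
\label{sec:consequences}

\begin{proof}[Proof of Corollary~\ref{cor:hard}]
Let $\rho$ bound the ratio, and normalize $\gamma_1=1$. If only bidders $1$ and $k$ bid, both on the same item, the higher weighted bid wins. Hence $\gamma_k\in[1/\rho,\rho]$, and binary search finds in polynomial time a rational $g_k$ with $|\gamma_k/g_k-1|\le2^{-n}/(4n)$.

Given a set packing instance $Y_1,\dots,Y_n$, let bidder $k$ report $[Y_k:(1+2^{-k})/g_k]$. Under the values $1+2^{-k}$, the best packing has maximum cardinality and beats every other packing by at least $2^{-n}$. The errors in the weights change the value of any packing by less than $2^{-n-1}$. So all allocations of maximum weighted welfare serve exactly this packing. By Theorem~\ref{thm:main}, so does the mechanism.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:budget}]
Apply Theorem~\ref{thm:main} to the profiles without maximum prices, and normalize $\gamma_1=1$. Take two items $j,j'$. Bidder $1$ is additive, values each of them at $10$, and has maximum price $1$. Bidder $2$ is additive with values $y/\gamma_2$ and $y'/\gamma_2$ and has no maximum price. All other values are zero.

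Bidder $1$ can buy $j$ for $y$, $j'$ for $y'$, and both for $y+y'$. No report gets them for less, since a single-minded bidder without a maximum price would use that report. At $(y,y')=(0.45,0.6)$ she therefore gets $j$ but not $j'$. By non-wastefulness bidder $2$ gets $j'$, and she pays at most $0.6/\gamma_2$ because she could report zero. At $(y,y')=(0.1,0.8)$ bidder $1$ gets both items. Bidder $2$ then gains by reporting her values from the first profile.
\end{proof}

Theorem~\ref{thm:main} fails if valuations are restricted to unit demand.

\begin{example}
\label{ex:unit}
Take two unit-demand bidders and two items $j,j'$. Let $d_i=v_i(\{j\})-v_i(\{j'\})$, and fix $q,q'>0$. Each bidder gets one item. If $d_1d_2\le0$, each gets a favorite item for free. If $d_1,d_2>0$, then bidder $1$ buys $j$ for $qd_2$ when $d_1\ge qd_2$, and otherwise bidder $2$ buys it for $d_1/q$. The other item is free. If $d_1,d_2<0$, the same rule applies with $j'$, $|d_i|$ and $q'$.

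This is a bidder-optimal stable matching with exchange rates. It is truthful, non-wasteful, responsive and continuous. For $q\ne q'$ it is not weighted VCG.
\end{example}

The hypotheses of at least two items, non-wastefulness and continuity are needed as well.

\begin{example}
With one item, giving it to bidder $1$ when $v_1\ge v_2^2$ and to bidder $2$ otherwise satisfies all the requirements. With several items, a second price auction of the single bundle $J$ violates only non-wastefulness. With three bidders, run weighted VCG with weights $(1,1,1)$ if $v_3\neq0$, and with weights $(1,2,1)$ if $v_3=0$. This violates only continuity.
\end{example}

\section{Conclusions}

For bidders with general valuations, weighted VCG is the only truthful auction that is non-wasteful, responsive and continuous. The variety that stable matchings offer to unit-demand bidders does not carry over. We leave three questions.

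\medskip
Our proof uses valuations with complementarities. It does not cover mechanisms defined only for substitutes, such as the $M^\natural$-concave valuations of Fujishige and Tamura \cite{FT}, for which the question in \cite{AMPP} was originally posed. Where between Example~\ref{ex:unit} and general valuations does the theorem begin to hold?

\medskip
Our discontinuous example differs from VCG only when a bidder reports zero. Without continuity, is every truthful, non-wasteful and responsive mechanism equal to a weighted VCG mechanism at almost every profile?

\medskip
Minimum prices make a mechanism wasteful. Can the duel be used to characterize mechanisms that leave items unsold, with general affine maximizers in place of weighted VCG?

\newpage
\appendix

\section{Analysis of the Duel}
\label{app:duel}

\subsection{Proof of Lemma~\ref{lem:duel}}

Choose $C>1+u(J)+\sum_kw_k(J)$ with $a,c>K(C)$. Let $h$ report $u^b$ with $b\ge0$. Let $i$ report $x$, which is either $L(a,z)$ or $[J:c]$. The optimal welfare exceeds $K(C)$, so the achieved welfare exceeds $C$. Therefore \emph{exactly one} of the following happens:
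\begin{itemize}
\itemsep0pt
\item $i$ receives a nonempty bundle;
\item $h$ receives $J$, and $b>C$.
\end{itemize}
We express this dichotomy in terms of each bidder's prices.

Let $B(x)$ be the sum of $P_h(J;x,w)$ and the utility of the valuation $u$ against $(x,w)$. If $b>B(x)$, then $J$ is the only bundle $h$ demands, so she receives it. Conversely, if she receives $J$, then $b>u(J)$ and she demands $J$, so $b\ge B(x)$. In particular $B(x)\ge C$.

With $i$'s prices evaluated at $(u^b,w)$, let
$$
G(x,b)=\begin{cases}\max\big(a-P_i(T),\ a+z-P_i(J)\big)&\text{if }x=L(a,z),\\ c-P_i(J)&\text{if }x=[J:c].\end{cases}
$$
Bidder $i$ receives a nonempty bundle if $G>0$, and does not if $G<0$. So $b>B(x)$ implies $G\le0$, and $b<B(x)$ implies $G\ge0$. Both conclusions are in fact strict, because a small shift of $a$ or $c$ shifts $G$ by the same amount and changes $B(x)$ continuously. Since $G$ is continuous in $b$, we obtain
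\begin{equation}
\label{eq:sign}
\operatorname{sign}G(x,b)=\operatorname{sign}\big(B(x)-b\big)\qquad\text{for all }b\ge0 .
\end{equation}

Against $[J:c]$, the valuation $u$ has utility zero, because for $b=0$ bidder $i$ receives $J$. Hence $B([J:c])=\beta(c)$. Also $B(L(a,0))=\alpha(a)+U(a)$, and $G(L(a,0),b)=a-P_i(T)$. So (\ref{eq:sign}) gives
\begin{align}
\label{eq:signJ}
\operatorname{sign}\big(c-P_i(J;u^b,w)\big)&=\operatorname{sign}\big(\beta(c)-b\big),\\
\label{eq:signT}
\operatorname{sign}\big(a-P_i(T;u^b,w)\big)&=\operatorname{sign}\big(\alpha(a)+U(a)-b\big).
\end{align}

\emph{Part (i).} Taking $b=\beta(c)$ in (\ref{eq:signJ}) gives $P_i(J;u^b,w)=c$. Applying (\ref{eq:signJ}) to the same $b$ and any $c'>c$ gives $\beta(c')>\beta(c)$. For any $b$, every large $c>P_i(J;u^b,w)$ has $\beta(c)>b$, so $\beta$ is unbounded. It is continuous by hypothesis.

\emph{Part (ii).} For $b=\alpha(a)+U(a)$, equation (\ref{eq:signT}) gives $P_i(T;u^b,w)=a$. Hence $P_i(J;u^b,w)=a+\Delta_i(u^b,w)$. Now apply (\ref{eq:signJ}) with $c$ equal to this number.

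\emph{Part (iii).} Equations (\ref{eq:signT}) and (\ref{eq:signJ}) give the signs of the two terms in $G(L(a,z),b)$. Comparing with (\ref{eq:sign}), we get
$$
P_h(J;L(a,z),w)+U(a,z)=B(L(a,z))=\max\big(\alpha(a)+U(a),\ \beta(a+z)\big).
$$
The same identity for $u=0$ reads $P_h(J;L(a,z),w)=\max(\alpha(a),\beta(a+z))$. Subtracting gives $U(a,z)=(U(a)-e)^+$.

Suppose that $u$ demands $X\ne\emptyset$ against $L(a,z)$. The argument so far used only $C>u(J)+\sum_kw_k(J)$, so it also applies to the valuation $[X:u(X)+1]$. That valuation has positive utility against $L(a,z)$, so the formula gives
$$
P_h(X;L(a,z),w)=P_h(X;[T:a],w)+e .
$$
Therefore
$$
U(a)\ \ge\ u(X)-P_h(X;[T:a],w)\ =\ U(a,z)+e\ =\ \max(U(a),e).
$$
So $e\le U(a)$, and $u$ demands $X$ against $[T:a]$.\qed

\subsection{Proof of Lemma~\ref{lem:threshold}}

Write $v_{-i}=(u,w)$. Both sides of the claimed equation are continuous in $v_{-i}$. It is therefore enough to prove it after an arbitrarily small perturbation, which we use to remove ties.

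Let $i$ report $[T:a]$. Say that $k\ne i$ is \emph{settled on} $Y_k$ if every bundle she demands contains $Y_k$ and has the same value as $Y_k$. She then receives exactly $Y_k$. By continuity of prices, she stays settled under small changes of the other reports.

Any bidder $k$ can be settled as follows. If all bundles she demands have value zero, she is settled on $\emptyset$. Otherwise let $Y_k$ be a demanded bundle of greatest value, and add $[Y_k:\delta]$ to her valuation for a small $\delta>0$. She is then settled on $Y_k$ and has positive utility. We do this for $h$ first and then for the others, with ever smaller $\delta$. Thus we may assume that every $k\ne i$ is settled, that $Y_h\ne\emptyset$, and that $U(a)>0$. The sets $Y_k$ are disjoint subsets of $S$.

By Lemma~\ref{lem:duel}(ii), there is $z_h\ge0$ with $\beta(a+z_h)=\alpha(a)+U(a)$. We show that $z_h=\Delta_i(v_{-i})$, by letting $i$ report $L(a,z)$.

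If $\Delta_i<z<z_h$, then $i$ receives $J$. But $e<U(a)$, so $h$ has positive utility by Lemma~\ref{lem:duel}(iii). This contradicts (A1).

If $z_h<z<\Delta_i$, then $i$ receives $T$. Since $e>U(a)$, Lemma~\ref{lem:duel}(iii) shows that $h$ receives nothing. Applied to any other bidder $k$, it shows that $k$ receives either $Y_k$ or nothing. So nobody receives any item of $Y_h$, although $h$ values $Y_h$. This contradicts (A2).\qed

\section{Proofs for Marginal Prices}
\label{app:marginal}

Throughout this appendix we assume $H(r-1)$.

\subsection{Proof of Lemma~\ref{lem:linear}}

Apply Lemma~\ref{lem:duel}(ii) with $u=0$. A bidder reporting $[J:b]$ is not interested, so $H(r-1)$ gives $\Delta_i([J:b],w)=W$. Hence, for large $a$,
\begin{equation}
\label{eq:alpha}
\alpha(a)=\beta(a+W).
\end{equation}
For any $u$, and $a$ large for $(u,w)$, Lemmas \ref{lem:duel}(ii) and \ref{lem:threshold} now become
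\begin{align}
\label{eq:huge}
\beta\big(a+\Delta_i(u^b,w)\big)-\beta(a+W)&=U(a)&&\text{for }b=\alpha(a)+U(a),\\
\label{eq:holder}
\beta\big(a+\Delta_i(u,w)\big)-\beta(a+W)&=U(a)&&\text{if $u$ demands a bundle of positive value.}
\end{align}
Write $p(a)=P_h(S;[T:a],w)$.

\medskip
\emph{Claim.} If $\gamma_{ih}t>W$, then $p(a)<t$ for every $a$ that is large for $([S:t],w)$.

Apply (\ref{eq:holder}) to $u=[S:t]$. If $p(a)<t$ for some large $a$, it gives $\Delta_i(u,w)>W$. If $p(a)=t$ for some large $a$, it gives $\Delta_i(u,w)=W$. These cannot both happen. As $p$ is continuous, either the claim holds or $p(a)\ge t$ for all large $a$.

Assume the latter. Pick $t'<t$ with $\gamma_{ih}t'>W$, and now let $u=[S:t']$. Then $U(a)=0$, so (\ref{eq:huge}) gives a number $b$ with $\Delta_i(u^b,w)=W$. Run the mechanism on $([T:a'],u^b,w)$, with $a'$ large for both $(u^b,w)$ and $([S:t],w)$. Bidder $i$ receives $T$, and $h$ receives nothing because $p(a')>t'$. By (A2), another bidder $k$ receives a nonempty subset of $S$. She is interested, so $(u^b,w_{-k})$ is admissible for the pair $i,k$. Equation (\ref{eq:holder}) for $k$ gives
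$$
\Delta_i(u^b,w)\ \ge\ W_i(S;u^b,w_{-k})\ \ge\ \gamma_{ih}t'\ >\ W,
$$
a contradiction. (If $r=1$, no such $k$ exists, and the contradiction arises without using the weights.) This proves the claim.

\medskip
\emph{Part (a).} Fix $t_1>W/\gamma_{ih}$, and write $\Delta(t)=\Delta_i([S:t],w)$. For $t\in[t_1,t_1+1]$ and $a$ large for $([S:t_1+1],w)$, the claim and (\ref{eq:holder}) give
$$
\beta(a+\Delta(t))-\beta(a+\Delta(t_1))=t-t_1 .
$$
The function $\Delta(t)$ is continuous, and $\Delta(t_1+1)>\Delta(t_1)$. So there are $c_0$ and $d_0>0$ such that, for each $d\in[0,d_0]$, the difference $\beta(c+d)-\beta(c)$ is the same for all $c>c_0$. This difference is a continuous and additive function of $d$, hence equals $\lambda d$. Thus $\beta$ is affine beyond $c_0$, with slope $\lambda>0$. By (\ref{eq:alpha}), $\alpha$ is eventually affine with the same slope.

\emph{Part (b).} Let $\emptyset\ne X\subseteq S$ and $t>W/\gamma_{ih}$. By the claim and monotonicity of prices, $[X:t]$ has positive utility. For sufficiently large $a$, equation (\ref{eq:holder}) gives
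\begin{equation}
\label{eq:f}
t-P_h(X;[T:a],w)=\lambda\big(\Delta_i([X:t],w)-W\big).
\end{equation}
The right side does not depend on $a$. The bound on $f_h(S;w)$ follows from the claim.

\emph{Part (c).} For sufficiently large $a$, bidder $h$ receives a subset of $S$, so $U(a)=\bar U$. The two statements are then (\ref{eq:huge}) and (\ref{eq:holder}). For the first, note that $b=\alpha(a)+\bar U$ takes all sufficiently large values.\qed

\subsection{Proof of Lemma~\ref{lem:slope}}

By (\ref{eq:inverse}) and the symmetry between $i$ and $h$, it suffices to prove $\lambda_{ih}(w)\le1/\gamma_{ih}$. We write $\alpha(a;w)$ to show the dependence on $w$.

\medskip
\emph{Claim.} Let $w$ be any profile containing an interested bidder, and let $a$ be large for $(0,w)$. Then there is an interested bidder $k$ such that
\begin{equation}
\label{eq:move}
\alpha(a;w)-1\le\alpha(a;w_k',w_{-k})
\end{equation}
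for every valuation $w'_k$ that is strictly greater than $w_k$ on each subset of $S$ where $w_k$ is positive.

Let $i$ report $[T:a]$ and let $h$ report $[J:\alpha(a;w)-1]$. Then $h$ receives nothing, so $i$ receives $T$ by the dichotomy in the proof of Lemma~\ref{lem:duel}. By (A2), some $k$ receives a nonempty $X\subseteq S$, and its price is at most $w_k(X)$. If $k$ switches to $w'_k$, her prices stay the same and her utility is positive. So $h$ still does not receive $J$, which gives (\ref{eq:move}).

\medskip
Now let $w$ be admissible. We consider two cases.

\emph{Case 1: nobody in $w$ is interested.} Fix a bidder $k$ in $w$, and apply the claim after adding $[S:\varepsilon]$ to $w_k$. She is the only interested bidder, and we may take $w'_k=[S:2\varepsilon]$. Letting $\varepsilon\to0$ gives $\alpha(a;w)-1\le\alpha(a;0,w_{-k})$ for all sufficiently large $a$. Hence $\lambda_{ih}(w)\le\lambda_{ih}(0,w_{-k})$. Erasing the bidders one by one gives $\lambda_{ih}(w)\le\lambda_{ih}(0)=1/\gamma_{ih}$.

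\emph{Case 2: somebody in $w$ is interested.} For each interested $k$ we construct an admissible profile $w^{(k)}$ of the form allowed in (\ref{eq:move}), with $\lambda_{ih}(w^{(k)})=1/\gamma_{ih}$. This is enough, because the claim then gives $\alpha(a;w)-1\le\max_k\alpha(a;w^{(k)})$ for all sufficiently large $a$.

Let $u=2w_k$, choose $t_2>t_1>W_i(S;u,w_{-k})/\gamma_{ih}$, and let $t\in\{t_1,t_2\}$. Suppose that $h$ reports $[S:t]$, $k$ reports $u$, and $i$ reports $[T:a]$ with $a$ sufficiently large. By Lemma~\ref{lem:linear}(b), $h$ receives $S$. So $k$ has utility zero. The profile $([S:t],w_{-k})$ is admissible for the pair $i,k$. The first statement of Lemma~\ref{lem:linear}(c), applied to $k$, therefore gives
$$
\Delta_i([S:t],u^b,w_{-k})=W_i(S;[S:t],w_{-k})=\gamma_{ih}t
$$
for all sufficiently large $b$. Fix a $b$ that works for both values of $t$, and put $w^{(k)}=(u^b,w_{-k})$. This profile is admissible for $i,h$, and $W_i(S;w^{(k)})=W_i(S;u,w_{-k})$. Lemma~\ref{lem:linear}(b) and (c), now applied to $h$, give
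$$
t-f_h(S;w^{(k)})=\lambda_{ih}(w^{(k)})\big(\gamma_{ih}t-W_i(S;w^{(k)})\big)\qquad\text{for }t=t_1,t_2 .
$$
Subtracting the two equations yields $\lambda_{ih}(w^{(k)})=1/\gamma_{ih}$.\qed

\subsection{Proof of Lemma~\ref{lem:inner}}

Fix $i$, and in this proof write $\gamma_k$ for $\gamma_{ik}$. Profiles $v$ list the bidders other than $i$ and have at most $r$ interested bidders. Whenever we run the mechanism, $i$ reports $[T:a]$ with $a$ sufficiently large for the profile at hand. \emph{Optimal} refers to allocations of $S$ that attain $W_i$. Put
\begin{gather*}
q_k(Y)=W_i(S;v_{-k})-W_i(S\setminus Y;v_{-k}),\qquad \sigma_k=W_i(S;v)-W_i(S;v_{-k}),\\
D=\Delta_i(v)-W_i(S;v).
\end{gather*}
As in (\ref{eq:vcg}), $\sigma_k$ is the maximum of $\gamma_kv_k(Y)-q_k(Y)$ over $Y\subseteq S$. It is attained by $k$'s bundle in any optimal allocation. Let $\bar U_k$ be $k$'s utility. By Lemmas \ref{lem:linear}(c) and \ref{lem:slope},
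\begin{equation}
\label{eq:shift}
\gamma_k\bar U_k=\sigma_k+D\qquad\text{if $k$ demands a subset of $S$ of positive value.}
\end{equation}
By (\ref{eq:f}) and Lemma~\ref{lem:slope}, $f_h(X;w)$ is continuous on admissible $w$. We must show that $\gamma_hf_h(X;w)=q_h(X)$ for nonempty $X$.

Call a bidder \emph{plain} if her valuation, restricted to subsets of $S$, is single-minded or zero. A plain bidder has at most one inclusion-minimal subset of $S$ of positive value.

\medskip
\emph{No price is too high.} Suppose that $\gamma_hf_h(X;w)>q_h(X)$. Choose such $h$, $X$ and admissible $w$ with the fewest non-plain bidders in $w$. Let $h$ report $[X:t]$. At $t=f_h(X;w)$ she demands $X$, with $\bar U_h=0$ and $\sigma_h>0$, so (\ref{eq:shift}) gives $D<0$. Lower $t$ slightly, so that still $D<0$ and $\sigma_h>0$.

Now $h$ receives nothing. By (A2), some $k$ receives a bundle $Y$ that meets $X$. By (\ref{eq:shift}), $0\le\gamma_k\bar U_k<\sigma_k$. So $k$'s bundle $Y^*$ in an optimal allocation has positive value, and
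$$
\gamma_k\big(v_k(Y^*)-f_k(Y^*)\big)\le\gamma_k\bar U_k<\sigma_k=\gamma_kv_k(Y^*)-q_k(Y^*).
$$
Thus $k$'s price for $Y^*$ is too high. Since $\sigma_h>0$, the optimal allocation gives $X$ to $h$, so $Y^*$ is disjoint from $X$. The minimal bundle $Y$ meets $X$, so $k$ is not plain. Hence $v_{-k}$ is an admissible counterexample with fewer non-plain bidders, a contradiction.

\medskip
\emph{No price is too low.} Suppose that $\gamma_hf_h(X;w)<q_h(X)$, again with the fewest non-plain bidders in $w$. Take an optimal allocation $(Y_k)$ for $w$ whose bundles are inclusion-minimal for their values. Add $[Y_k:\delta]$ to $w_k$ whenever $Y_k\ne\emptyset$. For small $\delta>0$ this preserves the strict inequality, the interested bidders and the plain bidders. The allocation $(Y_k)$ is still optimal, and now $W_i(S;w)>W_i(S;w_{-k})$ whenever $Y_k\ne\emptyset$.

Let $h$ report $[X:t]$ with $\gamma_hf_h(X;w)<\gamma_ht<q_h(X)$. She receives $X$, with $\bar U_h>0$ and $\sigma_h=0$, so (\ref{eq:shift}) gives $D>0$. Since $q_h(X)>0$, some $Y_k$ meets $X$. Every allocation that gives $X$ to $h$, or gives nothing to $k$, has weighted value less than $W_i(S;w)$. So $\sigma_k>0$.

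No price is too high, so $\gamma_k\bar U_k\ge\sigma_k>0$. Hence $k$ receives a nonempty bundle $Y$, which is disjoint from $X$. As the minimal bundle $Y_k$ meets $X$, bidder $k$ is not plain. By (\ref{eq:shift}),
$$
\gamma_k\big(v_k(Y)-f_k(Y)\big)=\sigma_k+D>\gamma_kv_k(Y)-q_k(Y).
$$
So $k$'s price for $Y$ is too low. Again $v_{-k}$ is an admissible counterexample with fewer non-plain bidders.\qed

\section{Proofs for Weights and Entry Fees}
\label{app:fees}

Fix two distinct items $j$ and $j'$. We write $j$ for the set $\{j\}$.

\begin{proof}[Proof of Lemma~\ref{lem:consistent}]
Take three bidders, say $1,2,3$. Let each of them report $[j:x_k]$ with $x_k>0$, and let all others report zero. For $i\in\{1,2,3\}$ we have $P_i(j')=0$, since by (A2) any positive bid on $j'$ alone would win it. Proposition~\ref{prop:marginal}, for $T=j'$ and then for $T=j$, gives
$$
P_i(J)=\max_{k\in\{1,2,3\}\setminus i}\gamma_{ik}x_k\qquad\text{and}\qquad P_i(j)=P_i(J).
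$$
By (A2), some $i$ receives $j$, and she satisfies $x_i\ge\gamma_{ik}x_k$ for both other bidders $k$.

If $\gamma_{12}\gamma_{23}\gamma_{31}>1$, we can choose bids with $x_1<\gamma_{12}x_2$, $x_2<\gamma_{23}x_3$ and $x_3<\gamma_{31}x_1$, which is a contradiction. If the product is less than $1$, the reverse cycle gives the same contradiction. So the product around every triangle is $1$, and we may take $\gamma_1=1$ and $\gamma_k=\gamma_{1k}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:fees}]
Here \emph{optimal} refers to the weighted welfare on $J$. We begin with an observation.
\begin{itemize}
\item[($*$)] If $k$ receives a nonempty bundle $Y$ that no optimal allocation gives her, then $\varphi_k<0$.
\end{itemize}
Indeed, by (\ref{eq:fee}), $Y$ maximizes $\gamma_kv_k-Q_k$ among nonempty bundles. By (\ref{eq:vcg}), it does not maximize this among all bundles. So $\gamma_kv_k(Y)-Q_k(Y)<0$. Her utility is non-negative, so $\varphi_k<0$.

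\medskip
\emph{No fee is positive.} Call a valuation \emph{anchored} if it vanishes on $J\setminus j$. Suppose that $\varphi_h(w)>0$, where $w$ now lists all bidders other than $h$. Choose $h$ and $w$ with the fewest non-anchored bidders in $w$.

\emph{Case 1: everyone in $w$ is anchored.} Then $Q_h(j;w)=W(J;w)$. Let $h$ report $[j:t]$ with
$$
W(J;w)<\gamma_ht<W(J;w)+\varphi_h(w).
$$
She receives nothing, although every optimal allocation gives her $j$. By (A2), some $k$ receives a bundle containing $j$, and $\varphi_k<0$ by ($*$). All valuations are anchored, so $W(J;v_{-k})=\gamma_ht=W(J\setminus j';v_{-k})$. Thus $Q_k(j')=0$, and (\ref{eq:fee}) gives $P_k(j')<0$. This is impossible.

\emph{Case 2: someone in $w$ is not anchored.} Let $h$ report $[J:c]$ with
$$
W(J;w)<\gamma_hc<W(J;w)+\varphi_h(w).
$$
We will change the reports of other bidders while maintaining
\begin{equation}
\label{eq:top}
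W(J;v_{-h})<\gamma_hc .
\end{equation}
Under (\ref{eq:top}), the only optimal allocation gives $J$ to $h$. So, by ($*$), any other bidder who receives a nonempty bundle has a negative fee.

Initially $h$ receives nothing, so by (A2) some $k$ receives a nonempty bundle. We first arrange that a non-anchored bidder does so. If $k$ is anchored, change her report to $[j:t]$ with
$$
Q_k(j)+\varphi_k<\gamma_kt<Q_k(j).
$$
She stays anchored and receives $j$. Inequality (\ref{eq:top}) still holds, because $Q_k(j)=\gamma_hc-W(J\setminus j;v_{-k})$. Some bidder values $J\setminus j$, so by (A2) some bidder receives a nonempty subset of $J\setminus j$. That bidder is not anchored.

In either case we have a non-anchored bidder $k'$ who receives a nonempty bundle, and so $\varphi_{k'}<0$. Note that $Q_{k'}(J)=\gamma_hc$. Change her report to the anchored valuation $[J:c']$ with
$$
\gamma_hc+\varphi_{k'}<\gamma_{k'}c'<\gamma_hc .
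$$
She receives $J$, and (\ref{eq:top}) still holds. Since $h$ receives nothing, $\gamma_hP_h(J)\ge\gamma_hc>W(J;v_{-h})$. So $\varphi_h>0$ at a profile with fewer non-anchored bidders, a contradiction.

\medskip
\emph{No fee is negative.} Suppose that $\varphi_h(w)<0$. Prices are non-negative, so $W(J;w)>0$. Take a bidder $k$ whose bundle $Y$ in an optimal allocation for $w$ has positive value, and add $[Y:\delta]$ to $w_k$. For small $\delta>0$ we still have $\varphi_h(w)<0$, and now $W(J;w)>W(J;w_{-k})$. Let $h$ report $[J:c]$ with
$$
W(J;w)+\varphi_h(w)<\gamma_hc<W(J;w).
$$
She receives $J$, so $k$ has utility zero. But
$$
W(J;v)=W(J;w)>\max\big(W(J;w_{-k}),\gamma_hc\big)=W(J;v_{-k}).
$$
Since $\varphi_k\le0$, equations (\ref{eq:vcg}) and (\ref{eq:fee}) show that $k$ has positive utility. This contradiction completes the proof.
\end{proof}

\end{document}
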